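\documentclass{amsart}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}

\begin{document}

\pagestyle{plain}

\title{Conjugacy and inclusion of morphic subshifts are decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that one can decide whether two morphic subshifts are conjugate, and whether one contains the other, with no assumption of minimality, aperiodicity or growth. This answers questions of Durand and Leroy and of B\'eal, Perrin and Restivo. We also prove that the morphic points of a morphic subshift are images of quasi-fixed points, as conjectured by Krawczyk.
\end{abstract}

\maketitle

\section{Introduction and definitions}

Minimal morphic subshifts are linearly recurrent (LR), so their return words are bounded in number and in relative length \cite{Du1,Du3}. Durand and Leroy \cite{DL} used this to decide whether two such subshifts are conjugate. They ask in \cite[Section 10.2]{DL} what happens without minimality, and note that even the equality and the inclusion of morphic languages are open. The equality problem goes back to Fagnot \cite{Fa}, who solved several special cases. B\'eal, Perrin and Restivo \cite{BPR} raise the equality and conjugacy problems for substitution shifts. We solve the conjugacy, inclusion and equality problems in general. We first fix the vocabulary.

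Alphabets are finite, $T$ is the shift and $L(\cdot)$ is the set of factors. A {\it coding} is a letter-to-letter morphism. The halves of $\xi\in A^{\ZZ}$ are $\xi^+=\xi_{[0,+\infty)}$ and $\xi^-=\xi_{(-\infty,0)}$.

An {\it HD0L sequence} is a sequence of words $U_n=\phi\sigma^n(u)$, where $u$ is a word, $\sigma$ is any endomorphism and $\phi$ is any morphism. Let $\Omega(U)$ be the set of two-sided sequences each factor of which occurs in some $U_n$. Such a set is a {\it morphic subshift}, and it is given by $(\phi,\sigma,u)$. An example is the substitution shift $X_\tau$, whose points have all their factors in words $\tau^n(c)$, with $c$ a letter.

If $u$ is a letter, $\sigma(u)$ begins with $u$ and $|U_n|\to\infty$, the limit $x$ of $U_n$ is a {\it morphic sequence}, and we set $\Omega(x)=\Omega(U)$. A two-sided sequence is morphic if both halves are, the left one being read backwards. Its orbit closure is then a morphic subshift. A point $z\in X_\tau$ is {\it quasi-fixed} if $\tau^r(z)=T^jz$ for some $r\geq1$ and $j\in\ZZ$.

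\begin{theo}\label{conj}
It is decidable whether two morphic subshifts are conjugate. When they are, a conjugacy can be computed.
\end{theo}

\begin{theo}\label{incl}
It is decidable whether $X\subset Y$ for morphic subshifts $X,Y$, and whether $L(x)\subset L(y)$ for morphic sequences $x,y$.
\end{theo}

Both results use the next one.

\begin{theo}\label{points}
Let $\tau$ be a non-erasing endomorphism, $\psi$ a coding and $\xi\in\psi(X_\tau)$. If one half of $\xi$ is morphic, then $\xi$ is morphic and is the image of a quasi-fixed point of $X_\tau$.
\end{theo}

For primitive substitutions, the description of the morphic points is due to Holton and Zamboni \cite{HZ}. Krawczyk \cite{Kr} obtained it for automatic points of automatic systems and conjectured the general case.

The difficulty is that a morphic subshift has no single scale. It may approach periodic orbits at polynomial speed, or generate one minimal subshift at several speeds. We treat its orbit closures one at a time, and measure words by counting the occurrences of a marker. Section \ref{secsync} adapts to these lengths the overlaps of Solomyak \cite{So} and the bounded balance of Culik and Harju \cite{CH}. It also provides the equality test for morphic sequences that we need as a tool; the pure and primitive cases of this test are in \cite{CH,Du2}. We give no complexity bound, and we do not decide the existence of a non-invertible factor map.

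We use the following standard facts. All constructions in them are effective.

\begin{enumerate}
\item[(F1)] HD0L sequences are closed under termwise products, changes of finitely many terms, restriction to an arithmetic progression and interleaving. They are closed under recursions in which each $W^i_{n+1}$ is a fixed product of words $W^j_n$ and of $n$-th terms of given HD0L sequences. Finite-state transducers preserve HD0L sequences, and morphic sequences when the output is infinite \cite{De}.
\item[(F2)] The set of $n$ such that $U_n$ lies in a given regular language is ultimately periodic.
\item[(F3)] A morphic sequence has a presentation with $\sigma$ non-erasing and $\phi$ a coding \cite{CN,Du4}. The same proof gives such a presentation of an HD0L sequence on each of finitely many progressions covering all large $n$. Hence every morphic subshift is some $\psi(X_\tau)$, with $\tau$ non-erasing and $\psi$ a coding. We always use such presentations.
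\item[(F4)] Suppose that, for each letter $c$, the set of letters of $\sigma^n(c)$ is independent of $n\geq1$. Then the number of letters of $\sigma^n(u)$ in a given subalphabet is eventually $0$ or equivalent to $\alpha n^d\theta^n$, with $\alpha>0$ and $\theta\geq1$ algebraic (see \cite{CLR}).
\item[(F5)] One can decide whether two integer linear recurrence sequences $a_n,a'_n$ agree for large $n$, and find a rank from which they do. If they tend to infinity, at most one $\beta\in\ZZ$ satisfies $a_n=a'_{n+\beta}$ for large $n$. One can decide whether it exists, and find it \cite{KL}.
\end{enumerate}

\section{The pieces of a morphic subshift}\label{secpieces}

Let $Y=\psi(X_\tau)$. Draw an edge from $c$ to each letter of $\tau(c)$. A {\it class} is a strongly connected component containing an edge. We say that $\tau$ is {\it stable} if the following hold.
\begin{itemize}
\item The hypothesis of (F4) is satisfied.
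\item Each class is either one letter occurring once in its own image, or is {\it branching}: each of its letters occurs at least three times in its own image.
\item The maps sending $c$ to the first and to the last letter of $\tau(c)$ are idempotent. For each class $C$, so are the maps sending $c\in C$ to the first and to the last letter of $C$ in $\tau(c)$.
\end{itemize}
Some power $\tau^r$ is stable. We may replace $\tau$ by it without changing $X_\tau$, provided we add new letters mapped onto the words $\tau^j(c)$, $j<r$. These letters occur in no image and we ignore them. For a branching class $C$, let $X_C$ be the subshift generated by the words $\tau^n(c)$, $c\in C$. All these words belong to $L(X_C)$.

By compactness, every $z\in X_\tau$ has desubstitutions $z=z^{(0)},z^{(1)},\dots$ in $X_\tau$, with
$$
\tau(z_0^{(n+1)})=p_nz_0^{(n)}s_n,\qquad z^{(n)}=T^{|p_n|}\tau(z^{(n+1)}).
$$
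The sequence $(p_n,z_0^{(n)},s_n)$ is an {\it address} of $z$. The images under $\tau^n$ of the letters of $z^{(n)}$ are the {\it blocks of level $n$}.

By \cite[Section 5]{BPR}, the fixed points of $\tau$ in $X_\tau$ lie in finitely many computable orbits. Each of their halves is ultimately periodic or is a finite word followed by some $\lim\tau^n(c)$. A point is {\it regular} if it is a shift of such a fixed point or of
\begin{equation}\label{reg}
\tau^n\bigl(\cdots\tau^{2r}(p)\tau^r(p)\,p\,c\,s\,\tau^r(s)\tau^{2r}(s)\cdots\bigr),
\end{equation}
where $\tau^r(c)=pcs$ with $p,s$ non-empty. Regular points are quasi-fixed and morphic, and we can enumerate presentations of them. Let $\F$ be a finite set containing one fixed point from each of the above orbits, and the points (\ref{reg}) with $r=1$ and $n=0$.

\begin{lemma}\label{address}
Let $z\in X_\tau$.
\begin{enumerate}
\item If $z$ has an eventually periodic address, it is regular. If it has an eventually constant address, it is a shift of a point of $\F$.
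\item The point $z$ has the same orbit closure as a point of $\F$.
\item If $z$ is not regular, its orbit closure is $X_C$ for a branching class $C$, and each half of $z$ contains every word of $L(X_C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in\ZZ$, let $I(i)$ be the union of the blocks containing $i$. These intervals partition $\ZZ$. If one of them, $I$, has a least element, this element begins a block at every level. By idempotence these blocks all come from one letter $c$, so $z_I=\lim\tau^n(c)$ is fixed by $\tau$. The same holds if $I$ has a greatest element. Thus, if $I(0)\neq\ZZ$, a shift of $z$ is a fixed point and we are done.

Suppose $I(0)=\ZZ$. Then $z^{(n)}$ is determined by the address from rank $n$ on, which gives (1). The letters $z_0^{(n)}$ eventually stay in a class $C$. If $C$ is not branching, the address is eventually constant. Otherwise the orbit closure of $z$ is $X_C$. This is also the orbit closure of the point of $\F$ given by an interior occurrence of $c\in C$ in $\tau(c)$.

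If $z$ is not regular, infinitely many $s_n$ contain a letter of $C$, since otherwise idempotence makes the address eventually constant. The same holds for $p_n$, and (3) follows.
\end{proof}

A {\it piece} of $Y$ is the orbit closure of a point. Every piece is generated by a point of $\psi(\F)$. So there are finitely many pieces and finitely many subshifts, as is known \cite{BPR}.

For a piece $P$, the set $P^\circ$ of its points with dense orbit is open in $P$. If $P^\circ$ has an isolated point, it is the orbit of a point of $\psi(\F)$. Otherwise it is uncountable, and we say that $P$ is {\it perfect}. A {\it marker} of a maximal piece $P$ is a word of $L(P)$ occurring in no other piece. If $P$ is not perfect, we also require its cylinder to be a single point.

Let $P$ be perfect. A {\it cover} of $P$ is a subshift $Z\subset X_\tau$ minimal among those with $\psi(Z)=P$. The points of $Z$ above $P^\circ$ have dense orbit in $Z$, and they are not all regular. Hence $Z=X_C$ for a branching class $C$, and all these points contain a letter of $C$. By compactness, the visits of $\psi(z)$, $z\in Z$, to a given compact subset of $P^\circ$ lie within bounded distance of letters of $C$ in $z$.

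We attach a primitive substitution to $Z$. Fix $m,G\geq1$ and consider words on the letters of $Z$ outside $C$. Set $u\equiv v$ if, for all $n\geq0$, the words $\tau^n(u)$ and $\tau^n(v)$ have the same length modulo $m$ and the same prefixes and suffixes of length at most $G$. This congruence is preserved by $\tau$. It has finite index, because there are finitely many morphisms into a given finite monoid.

Let $Z^*$ be the dense set of points of $Z$ with infinitely many letters of $C$ in each half. Write $z\in Z^*$ as $\cdots e_0u_0e_1u_1\cdots$, where the $e_i$ are its letters in $C$, and put $\hat z_i=(e_i,[u_i],e_{i+1})$. On the finite set of triples so obtained, let $\hat\tau(e,[u],e')$ be the list of the triples of $\tau(eue')$ whose first letter lies in $\tau(e)$. This is well defined. It is primitive, since every triple occurs in $\tau^n(e)$ for large $n$, and we have $\hat z\in X_{\hat\tau}$. A bounded window of $\hat z$ around $i$ determines the letters of $z$ within distance $G$ of $e_i$, and also $|u_i|$ modulo $m$.

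\begin{lemma}\label{ratio}
Let $P$ be perfect and let $E,E'$ be non-empty compact open subsets of $P^\circ$. There is $\kappa>0$ such that an orbit segment of $P$ with $N$ visits to $E$ has $\kappa N+o(N)$ visits to $E'$, uniformly as $N\to\infty$.
\end{lemma}

\begin{proof}
By density we may consider orbits of points $\psi(z)$, $z\in Z^*$. For $G$ large, both numbers of visits are, up to bounded errors, Birkhoff sums along $\hat z$ of non-negative, non-zero continuous functions. The subshift $X_{\hat\tau}$ is minimal and uniquely ergodic \cite{Qu}, and the lemma follows.
\end{proof}

The next lemma replaces the absence of high powers in LR sequences. It uses Hilbert's basis theorem in the manner of \cite{Ho}.

\begin{lemma}\label{period}
Let $b$ belong to a branching class $C$ such that $\psi(X_C)$ is infinite. One can compute $j_0$ such that, for all $n$, every period of $\psi\tau^{n+j_0}(b)$ exceeds $|\tau^n(b)|$.
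\end{lemma}

\begin{proof}
Write $\tau(b)=pvbs$, where $v$ begins with $b$. In the free group, let $e$ be the commutator of $\tau(v)$ and $pvp^{-1}$. Replace the letters by generic matrices of $SL_2$, and let $I_j$ be the ideal generated by the entries of $\tau^i(e)-\mathrm{Id}$, $i\leq j$. We can compute $j$ with $I_{j+1}=I_j$. As $\tau$ induces a ring endomorphism, the chain is stationary from $j$ on. Free groups embed in $SL_2(\ZZ)$. Hence a morphism into a free group that kills $e,\dots,\tau^j(e)$ kills every $\tau^i(e)$.

Put $j_0=j+2$, and suppose the least period $q$ of $\psi\tau^{n+j_0}(b)$ is at most $|\tau^n(b)|$. Let $g=\psi\tau^{n+i}$ with $0\leq i\leq j$. The words $g\tau(vb)$ and $g(vb)$ are factors of this periodic word, and have borders $g\tau(b)$ and $g(b)$ of length at least $q$. So $q$ divides $|g\tau(v)|$ and $|g(v)|$. It follows that $g\tau(v)$ and $g(pvp^{-1})$ are powers of one word, and $g(e)=1$.

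This equality therefore holds for all $i\geq 0$. The primitive roots of the words $\psi\tau^{n+i}(v)$ are then all conjugate, so $\psi(X_C)$ is finite, a contradiction.
\end{proof}

\section{The morphic points}

We begin with primitive substitutions. In this case, if the subshift is infinite, desubstitutions are unique \cite{Mo}.

\begin{lemma}\label{prim}
Let $\mu$ be a primitive substitution and $h$ a morphism such that $h(X_\mu)$ generates an infinite subshift. If $\zeta\in X_\mu$ and $x=h(\zeta^+)$ is morphic, then the address of $\zeta$ is eventually periodic.
\end{lemma}

\begin{proof}
The sequence $x$ is uniformly recurrent, morphic and not periodic. By \cite[Theorems 2 and 3]{Du3} it is LR and has finitely many derived sequences. Recall that the derived sequence on a prefix $v$ codes the successive return words to $v$, numbered in order of first appearance. By \cite{Du1} there is $K$ such that each factor $v$ has at most $K$ return words, all of length between $|v|/K$ and $K|v|$.

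Let $\theta$ be the dominant eigenvalue of $\mu$. For large $n$, the images of letters under $h_n=h\mu^n$ have length comparable to $\theta^n$. Let $v_n$ be the prefix of $x$ of length $\lfloor\theta^n\rfloor$, and $D_n$ the derived sequence on $v_n$. There is $k$, independent of $n$, such that for $c_1\cdots c_k\in L(X_\mu)$ the return words to $v_n$ starting in $h_n(c_1)$ can be read in $h_n(c_1\cdots c_k)$. Let $\lambda_n(c_1\cdots c_k)$ be the list of their numbers. These lists have bounded length. Sliding $\lambda_n$ along the right half of $\zeta^{(n)}$ gives $D_n$, preceded by a bounded number $j_n$ of letters.

The triple $(\lambda_n,j_n,D_n)$ takes finitely many values. If it is the same for $n$ and $n'$, then $\omega=\zeta^{(n')}$ has the following property: $x$ is a suffix of $h_n(\omega^+)$ starting inside $h_n(\omega_0)$.

For fixed $n$, only finitely many $\omega\in X_\mu$ have this property. Indeed, $\omega_{[-l,l]}$ occurs in a word $\mu^i(cc')$ of length $O(l)$, with $cc'\in L(X_\mu)$ and $i$ depending only on $l$. It is determined by an occurrence of $x_{[0,l)}$ in $h_n\mu^i(cc')$. Such occurrences are at least $l/K$ apart, so their number is bounded independently of $l$.

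Thus there are finitely many points $\zeta^{(n)}$. As desubstitutions are unique, the address is eventually periodic.
\end{proof}

Let $P$ be a perfect piece with cover $Z=X_C$. Fix a word $w\in L(P)$ whose cylinder in $P$ lies in $P^\circ$. For $z\in Z^*$, let $(t_i)_{i\in\ZZ}$ be the occurrences of $w$ in $\xi=\psi(z)$. The {\it $m$-skeleton} of $\xi$ is the sequence of the pairs
$$
\bigl(\xi_{[t_i,t_i+m)},\ t_{i+1}-t_i\bmod m\bigr).
$$
Each $t_i$ lies at bounded distance from a letter of $C$. Boundedly many letters of $C$ lie between $t_i$ and $t_{i+1}$, because $w$ occurs in $\psi\tau^n(c)$ for some $n$ and all $c\in C$. So, for $G$ large, the skeleton is a shift of $h(\zeta)$, where $h$ is a morphism and $\zeta$ is a higher block recoding of $\hat z$. The corresponding higher block presentation $\mu$ of $\hat\tau$ is primitive. Hence the skeletons lie in a minimal morphic subshift $M_m$.

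\begin{lemma}\label{skel}
The subshift $M_m$ is infinite for every large prime $m$.
\end{lemma}

\begin{proof}
If the differences $t_{i+1}-t_i$ are bounded, then for large $m$ a periodic skeleton would make $P$ finite.

Otherwise there are arbitrarily long words $u$ between consecutive letters $e,e'$ of $C$. Every such word comes, by repeated application of $\tau$, from one lying inside some $\tau(c)$. By idempotence we can choose $eu_0e'$ such that
$$
\tau^n(eu_0e')=E_nu_nE'_n,\qquad u_{n+1}=s\,\tau(u_n)\,p,\qquad |u_n|\to\infty .
$$
Here $u_n$ has no letter in $C$, the word $E'_n$ begins with $e'$, and $E_n$ ends with $e$ and is a suffix of $E_{n+1}$. The number of occurrences of $w$ in $\psi(E_n)$ tends to infinity. Fix one of them. The gap between occurrences of $w$ that contains the middle of $u_n$ begins boundedly many occurrences later, and has length $|u_n|+O(1)$. These bounds do not depend on $m$.

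Suppose $M_m$ is a periodic orbit. For large $n$, a fixed part of the skeleton of $\psi(E_n)$ then determines the rest of the skeleton. So $|u_n|\bmod m$ eventually takes at most $K$ values, with $K$ independent of $m$.

But, from some rank on, $|u_n|$ satisfies a monic integer linear recurrence with non-zero constant term. Modulo a large prime it is purely periodic from that rank, and it takes more than $K$ values because $|u_n|\to\infty$. This is a contradiction.
\end{proof}

\begin{prop}\label{strong}
Let $Z$ be a cover of a perfect piece, and let $z,z'\in Z$ be non-regular points with dense orbit. Then $\psi(z)^+$ is not morphic. Moreover, $\psi(z)^-=\psi(z')^-$ implies $\psi(z)=\psi(z')$.
\end{prop}

\begin{proof}
By Lemma \ref{address}, $z$ and $z'$ belong to $Z^*$. Let $m$ be a large prime. If the origin is moved to a letter of $C$, the desubstitutions of $z$ give those of $\hat z$ and of $\zeta$, and the address of $\zeta$ determines that of $z$. By Lemmas \ref{address}, \ref{prim} and \ref{skel}, the right half of the skeleton of $\psi(z)$ is not morphic. A finite-state transducer computes it from $\psi(z)^+$, which proves the first assertion.

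Suppose that $\psi(z)\neq\psi(z')$ have the same left half. For $m$ large, their skeletons are distinct points of $M_m$ that agree on a left half-line. Now $M_m$ is conjugate to the subshift of a primitive substitution \cite[Theorem 3.1]{DL}. In such a subshift only finitely many orbits contain a member of a pair of this kind \cite{Qu}. The substitution permutes these orbits, by uniqueness of desubstitution. Their points are therefore quasi-fixed, hence morphic. So the skeleton of $\psi(z)$ is morphic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
By symmetry suppose $\xi^+$ is morphic. Let $P$ be the orbit closure of $\xi$. If $P$ is not perfect, $\xi$ is a shift of a point of $\psi(\F)$. Otherwise lift $\xi$ to a cover of $P$. The lift has dense orbit, so it is regular by Proposition \ref{strong}. In both cases $\xi$ is the image of a regular point.
\end{proof}

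\begin{cor}\label{asym}
Two distinct points of a morphic subshift that agree on a half-line are morphic.
\end{cor}

\begin{proof}
We may suppose they have the same left half. By Theorem \ref{points}, if one is morphic then so is the other. If neither is, Lemma \ref{address} shows that both have the same language as their common left half. They generate the same piece, which must be perfect. Their lifts to a cover contradict Proposition \ref{strong}.
\end{proof}

\section{A sufficient condition for synchronization}\label{secsync}

A {\it pair} consists either of two morphic sequences $x,y$, or of two HD0L sequences $U,V$ with $|U_n|-|V_n|$ bounded. We take disjoint alphabets for the two members.

The pair $(U,V)$ is {\it locally equivalent} if there is $R$ with the following property. For all large $n$ and all positions $i$ farther than $R$ from the ends of both words, the letter of $V_n$ at $i$ is a fixed function of the factor of $U_n$ on $[i-R,i+R]$, and conversely. For $(x,y)$ the definition is the same, with a left end only. The local rule then induces a conjugacy $f:\Omega(U)\to\Omega(V)$.

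A {\it synchronization} of $(U,V)$ is an HD0L sequence of shuffles of $U_n$ and $V_n$ in which, over all prefixes, the numbers of letters from the two alphabets have bounded difference. For $(x,y)$ it is a morphic shuffle with the same property. By (F1) and (F2), it gives a morphic presentation of the sequence $(x_i,y_i)_{i\geq0}$.

\begin{prop}\label{sync}
There is a semi-algorithm that returns a synchronization of every locally equivalent pair, and whose output is always a synchronization.

Suppose that inclusion of morphic subshifts is decidable, that one can tell which pieces are finite and which are perfect, and that markers of infinite maximal pieces are computable. Then it can be made to halt on every pair, with either a synchronization or the answer that the pair is not locally equivalent.
\end{prop}

\begin{proof}
We describe a recursive construction for a locally equivalent pair, and return to the algorithm at the end. Write $U_n=\phi\sigma^n(u)$ and $V_n=\psi\tau^n(v)$, removing unused letters. For a pair $(x,y)$ these are the defining prefixes, and we may replace $\sigma$ and $\tau$ by unrelated powers. For a pair $(U,V)$ we may pass to arithmetic progressions, by (F1). Prefixes and suffixes of bounded length are constant along suitable progressions, so we may add or remove them.

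Suppose $pe$ is a prefix of $\sigma^j(u)$ and $\sigma(e)=qes$. The positions
$$
|\sigma^n(p)\sigma^{n-1}(q)\cdots\sigma(q)q|+\mathrm{const}
$$
in the words $\sigma^{n+j}(u)$ form a {\it ray}. Along progressions, the ends of the words are rays. The factors between two rays form a {\it segment}. Up to bounded words at its ends, an unbounded segment is $\sigma^n(\bar e\,u'\,\bar e')$ for a word $u'$ and new letters $\bar e\mapsto\bar es$ and $\bar e'\mapsto q'\bar e'$. So it has a presentation of the same kind.

The {\it size} of the pair is the total number of subshifts of the two sets $\Omega((\sigma^n(u))_n)$ and $\Omega((\tau^n(v))_n)$, taken before coding. Higher block presentations do not change it. Passing to progressions or to segments can only shrink these two sets. We argue by induction on the size. A progression on which one of the sets shrinks is handled by induction.

\medskip
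{\it Case 1: $\Omega(U)$ is finite.} Then so is $\Omega(V)$. By compactness, the words are periodic outside a bounded neighborhood of their ends. Along progressions we have $U_n=pq^{k_n}s$ and $V_n=p'q'^{k_n}s'$ with $|q|=|q'|$. These expressions are found by search, using (F2) and (F5). A transducer turns $U_n$ into the synchronization $pp'(qq')^{k_n}ss'$. For a pair $(x,y)$, both sequences are ultimately periodic and we proceed in the same way.

\medskip
In the other cases, choose an infinite maximal piece $P$ of $\Omega(U)$. Choose markers $w$ of $P$ and $w'$ of $P'=f(P)$, and call their occurrences {\it marks}. Pass to higher block presentations, padding finite words on the right with a new fixed letter. The marks are then the occurrences of certain letters. We take $\sigma$ and $\tau$ stable.

\medskip
{\it Case 2: $P$ is not perfect.} Then $P'$ is not perfect either. Each marker occurs at most once in a point of its subshift. So the distance between marks tends to infinity away from the ends. Moreover, there is $k$ such that $i\mapsto i+k$ matches the marks of $U_n$ with those of $V_n$, except within bounded distance of the ends.

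Call $c$ {\it active} if $\sigma(c)$ contains a mark, or equivalently an active letter. A letter with two active children produces two nearby marks after two steps. It can therefore occur only near the ends. Along progressions we may thus write $u=u_1u_2u_3$ with $\sigma(u_1)=u_1s$ and $\sigma(u_3)=tu_3$, so that
$$
\sigma^n(u)=u_1\,s\,\sigma(s)\cdots\sigma^{n-1}(s)\ \sigma^n(u_2)\ \sigma^{n-1}(t)\cdots\sigma(t)\,t\,u_3,
$$
and so that every active letter in the iterates of $su_2t$ has exactly one active child. Such a decomposition is found by search. Passing to progressions again, the marks of $\sigma^n(su_2t)$ follow finitely many rays.

Hence $U_n$ has $\alpha n+O(1)$ {\it left marks} at positions $a_0<a_1<\cdots$ independent of $n$. They are followed by a fixed number of marks on rays, and then by $\omega n+O(1)$ {\it right marks} at fixed distances from the right end. The $O(1)$ terms are eventually constant. If $\alpha=0$ we discard the marks that stay near the left end, and similarly if $\omega=0$. We do the same for $V_n$, with primes.

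We have $\alpha>0$ if and only if $\alpha'>0$. In that case $a'_{i+\beta}=a_i+k$ for some $\beta$ and all large $i$. We compute $\beta$ by applying (F5) to the gaps $g_i=a_{i+1}-a_i$ and $g'_i$. Discarding finitely many marks, we arrange that $\beta=0$. We do the same on the right. Now the two words have equally many marks, and marks of equal rank are at bounded distance.

For a pair $(U,V)$ we claim that $\alpha=\alpha'$, and hence $\omega=\omega'$. Suppose that $\alpha>\alpha'$. For $\alpha'n+O(1)\leq i\leq\alpha n-O(1)$, the $i$-th gap is a left gap of $U_n$ and a right gap of $V_n$. As a right gap it has rank $i+\alpha'+\omega'$ in $V_{n+1}$. Therefore $g_i=g_{i+\alpha'+\omega'}$ for all large $i$, which contradicts $g_i\to\infty$. The case $\alpha<\alpha'$ is symmetric.

Cut both members at their marks. We obtain finitely many pairs of segments: those between left marks, indexed by their rank in a progression, those between right marks, and a bounded number in the middle. For $(x,y)$ only the first kind occurs. These pairs are locally equivalent. They have smaller size, as they have no interior marks. By induction and (F1), we can concatenate their synchronizations into one for the given pair.

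\medskip
{\it Case 3: $P$ is perfect.} Let $N$ and $N'$ count marks. Set $\rho_n=N(\sigma^n(u))$ and $\rho'_n=N'(\tau^n(v))$. Since $P$ and $P'$ are images of branching classes, the growth rates $\theta,\theta'$ given by (F4) exceed $1$. Define an additive length by
$$
\ell(c)=\lim_{n\to\infty}N(\sigma^n(c))/\rho_n .
$$
It satisfies $\ell(\sigma(c))=\theta\ell(c)$. Call $c$ {\it big} if $\ell(c)>0$. Choosing a child with probability proportional to its length defines a Markov chain on the big letters. Call its recurrent states {\it final}. They carry all but a proportion $o(1)$ of $\ell(\sigma^j(u))$ as $j\to\infty$. As $\theta>1$, a final letter belongs to a branching class $C$. We have $\phi(X_C)=P$, since $w$ occurs in $\phi(X_C)$. We use the same notions for $\tau$, with length $\ell'$.

\smallskip
{\it Step 1: comparison of the marks.} The set $f^{-1}[w']$ is a compact open subset of $P^\circ$. So, away from the ends, every mark of the second member is at bounded distance from a mark of the first. Apply Lemma \ref{ratio} to $[w]$ and $f^{-1}[w']$. The ratio of the two numbers of marks along a block $\sigma^n(c)$, with $c$ final, tends to a constant $\kappa$ independent of $c$. Cut $\sigma^n(u)$ into blocks of level $n-j$, and let $n$ and then $j$ tend to infinity. The numbers of marks before position $t$ satisfy
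\begin{equation}\label{marks}
N'[0,t)=\kappa N[0,t)+o(\rho_n),\qquad\hbox{uniformly for }t\leq|U_n| .
\end{equation}
For a pair $(U,V)$ this gives $\rho'_n\sim\kappa\rho_n$ and $\theta=\theta'$, and we take $n'=n$ and $\gamma=1$ below. For a pair $(x,y)$, call $\gamma>0$ {\it admissible} if it is the limit of $\rho'_{n'}/(\kappa\rho_n)$ along some sequence with $n,n'\to\infty$. We work along such a sequence, with $\gamma\in[1,\theta']$.

\smallskip
{\it Step 2: overlaps.} An {\it overlap} consists of prefixes $pc$ of $\sigma^j(u)$ and $p'c'$ of $\tau^j(v)$, for some $j$, whose {\it tiles}
$$
\bigl(\ell(p),\ell(pc)\bigr)\quad\hbox{and}\quad\bigl(\gamma\ell'(p'),\gamma\ell'(p'c')\bigr)
$$
intersect. Its {\it offset} is $\delta=\ell(p)-\gamma\ell'(p')$ and its {\it type} is $(c,c',\delta)$. Its {\it lag} is $\Delta=|\sigma^n(p)|-|\tau^{n'}(p')|$.

We claim that for every rational $\epsilon>0$ one can compute $\eta>0$, independent of $\gamma$, with the following property. Suppose two overlaps have the same letters, intersections of length at least $\epsilon$, and offsets with $|\delta-\delta^*|<\eta$. Then $\delta=\delta^*$, and $\Delta=\Delta^*$ for large $n$.

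Subdivide the tile of $c'$ a computable number $i$ of times, so as to find the tile of a final letter $b$ in the middle third of the first intersection. If $\eta<\epsilon/3$, the corresponding tile is interior to the second intersection. Let $H$ be the image of the word $\phi\sigma^n(c)$ under the local rule. By (\ref{marks}), for large $n$ the two overlaps give two occurrences in $H$ of $W=\psi\tau^{n'-i}(b)$. Their starting points are at distance $q=|\Delta-\Delta^*|$, and are separated by $(|\delta-\delta^*|+o(1))\kappa\rho_n$ marks.

Suppose $q>0$. Then either $q\geq|W|$ or $q$ is a period of $W$. By Lemma \ref{period}, $q$ is at least the length of the factor $W_0=\psi\tau^{n'-i-j_0}(b)$ of $W$. Reducing positions modulo $q$, we find at least as many marks between the two starting points as in $W_0$. This number is $(\gamma\theta'^{-i-j_0}\ell'(b)+o(1))\kappa\rho_n$. For $\eta$ small enough this is impossible. So $q=0$ for large $n$, and then $\delta=\delta^*$. This proves the claim.

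Let $\lambda$ be the least length of a non-empty tile. Every such tile has an overlap of length at least $\lambda/2$. The offsets of its other overlaps differ from that one by sums of boundedly many tile lengths. Hence {\it the number of types has a computable bound $K$}, independent of $\gamma$. The claim also shows that {\it two overlaps of the same type have the same lag for large $n$}.

\smallskip
{\it Step 3: matching the levels for a pair $(x,y)$.} Among the first $K+1$ overlaps, two have the same type. So $\gamma=\ell(q)/\ell'(q')$, where $q$ and $q'$ are the words between them. These words belong to a computable finite set. Hence the admissible numbers in $[1,\theta']$ lie in a computable finite set $\Gamma$.

The set of admissible numbers is non-empty and is invariant under multiplication by $\theta^{\pm1}$ and $\theta'^{\pm1}$. Therefore $\theta^r=\theta'^{r'}$ for some positive integers $r,r'$ with $r\leq\#\Gamma$. We pass to these powers and recompute $K$ and $\Gamma$.

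The polynomial exponents $d,d'$ of $\rho_n,\rho'_n$ are now equal. Indeed,
$$
\log(\rho'_n/\rho_n)=(d'-d)\log n+\mathrm{const}+o(1),
$$
so $d\neq d'$ would make every positive number admissible. Thus there is $\beta\in\ZZ$ such that $\rho'_{n+\beta}/(\kappa\rho_n)$ tends to some $\gamma\in\Gamma$. We take $n'=n+\beta$. Equality of lags gives $|\sigma^n(q)|=|\tau^{n+\beta}(q')|$ for large $n$, so (F5) computes $\beta$ from $\gamma$. For a pair $(U,V)$ we simply put $\beta=0$.

\smallskip
{\it Step 4: the shuffle.} The {\it children} of an overlap are the overlaps formed by a letter of $\sigma(c)$ and a letter of $\tau(c')$. Their types, from left to right, depend only on its type. Every overlap descends from an initial one, with $j=0$. So we can list the types, each with the lag $\Delta_o(n)$ of a representative.

The initial overlaps and the children of the representatives have the lags prescribed by their types. These are finitely many identities between linear recurrences, so they hold from a computable rank $n_0\geq|\beta|$. By induction on the generation, every overlap of type $o$ has lag $\Delta_o(n)$ for all $n\geq n_0$.

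Cut the two members at the positions $|\sigma^{n_0}(p)|$ and $|\tau^{n_0+\beta}(p')|$ given by the overlaps of one generation. Corresponding cuts are at bounded distance. Let $o_1,\dots,o_k$ be the children of an overlap of type $o$. Consider the two words lying between the last descendant of $o_i$ and the first descendant of $o_{i+1}$, both taken $m$ generations further down. They depend only on $o$, $i$ and $m$.

A line of last children, or of first children, has eventually periodic types. So, along progressions of $m$, these words form a pair of segments whose starting points have constant difference. This pair is locally equivalent. Before coding, its first word is empty or is the image under $\sigma^{n_0}$ of one big letter followed by letters that are not big. Big letters therefore occur only near its left end, and the pair has smaller size.

Let $Q_{o,i}(m)$ be the synchronization given by induction. Let $W_o(0)$ be the empty word, and put
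$$
W_o(m+1)=W_{o_1}(m)\,Q_{o,1}(m)\,W_{o_2}(m)\cdots Q_{o,k-1}(m)\,W_{o_k}(m).
$$
These are HD0L sequences by (F1). The difference of the two letter counts is bounded at the cuts and inside each $Q_{o,i}(m)$.

For a pair $(x,y)$, the first overlap is its own first child, and the corresponding words $W_o(m)$ converge to a synchronization. For a pair $(U,V)$, we concatenate the words $W_o(m)$ of the initial overlaps with synchronizations of the segments before, between and after them. These segments have smaller size for the same reason as above. This ends Case 3.

\medskip
It remains to describe the algorithm. A run chooses, at each stage, the progressions, the case, the words $w,w'$ and the number $\gamma$. It tests the numerical equalities used above, and fails if one is false or if more than $K$ types appear. Whatever the choices, a completed run has cut the two members into corresponding segments with cuts at bounded distance. So it returns a synchronization. Running all choices in parallel proves the first assertion.

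Under the additional hypotheses we can detect shrinking, determine the case, and compute $P$ and $w$. There remain finitely many choices of $P'$, among the maximal pieces of the same kind, and of $\gamma$. The searches of Cases 1 and 2 then terminate whether or not the pair is locally equivalent, and the size decreases at each recursive call. Thus there are finitely many runs, all finite. If they all fail, the pair is not locally equivalent.
\end{proof}

\begin{cor}\label{equal}
One can test whether two morphic sequences $x,y$ are equal.
\end{cor}

\begin{proof}
Search in parallel for a position where they differ and for a synchronization. One search succeeds. In the second case, compute the letters occurring in $(x_i,y_i)_{i\geq0}$.
\end{proof}

\section{Inclusion}

\begin{proof}[Proof of Theorem \ref{incl}]
Let $Y=\psi(X_\tau)$. By Lemma \ref{address}, $X$ is the union of the orbit closures of finitely many computable morphic points. So it suffices to decide whether a morphic point $\xi$ belongs to $Y$.

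If it does not, some factor of $\xi$ occurs in no word $\psi\tau^n(c)$, and we find it by (F2). If it does, the proof of Theorem \ref{points} shows that it is the image of a regular point. We find this point by enumeration and Corollary \ref{equal}. We run the two searches in parallel.

Next, $L(x)\subset L(y)$ holds if and only if $x$ is a shift of $y$ or the right half of a point of $\Omega(y)$. In the second case this point is the image of a regular point, since its right half is morphic. So we compare $x$ with the shifts of $y$ and with the right halves of these images. In parallel, we look for a factor of $x$ outside $L(y)$.
\end{proof}

\begin{cor}
It is decidable whether a morphic sequence is recurrent, whether two morphic sequences have infinitely many common factors, and whether a given sliding block code maps one morphic subshift onto another.
\end{cor}

\begin{proof}
The first condition is $L(x)\subset L(Tx)$. The second says that some piece of $\Omega(x)$ is contained in $\Omega(y)$. The third is an equality of morphic subshifts, by (F1).
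\end{proof}

We can now check the additional hypotheses of Proposition \ref{sync}. Theorem \ref{incl} computes the pieces and their order by inclusion. A piece is finite when its generating point is periodic, which is decidable \cite{Du4}. It is perfect if and only if it is infinite and equal to some $\psi(X_C)$. A marker of an infinite maximal piece is found by searching the factors of its generating point, using (F2). For a non-perfect piece, we require the factor to occur only once in that point.

\section{Conjugacy}

\begin{lemma}\label{inj}
It is decidable whether a coding $\pi$ is one to one on a morphic subshift $J$. If it is, its inverse can be computed.
\end{lemma}

\begin{proof}
If $\pi$ is one to one, its inverse is a sliding block code. We find it by inspecting longer and longer words of $L(J)$. Otherwise we claim that two distinct morphic points have the same image. We then find them among the images of regular points, by Corollary \ref{equal}.

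Let $\xi\neq\xi'$ have the same image, and let $E$ be the orbit closure of $(\xi,\xi')$. If $\xi$ and $\xi'$ agree on arbitrarily long intervals, $E$ contains a pair of distinct points that agree on a half-line. Corollary \ref{asym} then proves the claim.

If not, $E$ misses the diagonal. Replace it by a minimal subset. Its projections $M_1,M_2$ are minimal and have the same image $M$ under $\pi$.

Suppose $M$ is finite. If some $M_i$ is infinite, $\pi$ is not one to one on the orbit of a morphic point of $M_i$. If both are finite, any element of $E$ is a pair of periodic points.

Suppose $M$ is infinite. Choose $(\xi,\xi')\in E$ with $\xi$ morphic. Write $J=\psi(X_\tau)$ and lift $\xi'$ to a point $z$ of a minimal subshift of $X_\tau$. This subshift is a cover of $M$ for the coding $\pi\psi$. Since $\pi\psi(z)=\pi(\xi)$ is morphic, $z$ is regular by Proposition \ref{strong}. So $\xi'$ is morphic.
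\end{proof}

\begin{lemma}\label{pointed}
Given two-sided morphic points $\xi$ and $\eta$, one can decide whether a conjugacy of their orbit closures sends $\xi$ to $\eta$, and compute it if so.
\end{lemma}

\begin{proof}
If the conjugacy exists, the right halves form a locally equivalent pair, and so do the reversed left halves. Apply the halting form of Proposition \ref{sync} to both pairs. Either the answer is negative, or we obtain a morphic presentation of $(\xi_i,\eta_i)_{i\in\ZZ}$. The conjugacy then exists if and only if both projections are one to one on the orbit closure of this point. We conclude with Lemma \ref{inj}.
\end{proof}

\begin{prop}\label{list}
Let $P$ and $P'$ be pieces of morphic subshifts. One can compute a finite list of conjugacies from $P$ to $P'$ such that every conjugacy from $P$ to $P'$ is a member of the list composed with a power of $T$.
\end{prop}

\begin{proof}
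Suppose first that both pieces are infinite and minimal. By \cite{DL} there is a computable $R$ such that every factor map from $P$ to $P'$ is, up to a power of $T$, a sliding block code of radius at most $R$. We test these codes with Theorem \ref{incl} and Lemma \ref{pointed}. If only one of the pieces is infinite and minimal, the list is empty.

In the remaining cases, call $\xi\in P^\circ$ {\it special} if $P$ is not perfect, or if the set of limit points of $T^{-n}\xi$, $n\to+\infty$, is smaller than $P$. Conjugacies preserve special points. Special points exist. Indeed, if $P$ is perfect and not minimal, a word whose cylinder lies in $P^\circ$ occurs with unbounded gaps, so some point has a first occurrence of it.

We claim that every special point is a shift of a point of $\psi(\F)$, in the notation of Section \ref{secpieces}. We know this when $P$ is not perfect. Otherwise lift the point to a cover $X_C$. The lift contains a letter of $C$. It has a first one, since otherwise its left half would contain blocks $\tau^n(c)$, $c\in C$, of all levels. Move the origin to this letter and desubstitute in $X_C$. Each $z_0^{(n)}$ is then the first letter of $C$ in $\tau(z_0^{(n+1)})$. By idempotence the address is constant, and Lemma \ref{address} proves the claim.

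It now suffices to apply Lemma \ref{pointed} to the finitely many pairs of generators of $P$ and $P'$ that come from the two sets $\F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conj}]
Let $X$ and $Y$ be the two subshifts, and let $P_1,\dots,P_d$ be the pieces of $X$. We run through the isomorphisms $P_i\mapsto P'_i$ between the ordered sets of pieces of $X$ and $Y$. For each one, we run through the choices of conjugacies $f_i:P_i\to P'_i$ from the lists of Proposition \ref{list}. Every conjugacy from $X$ to $Y$ gives such a choice, together with integers $k_i$ such that
\begin{equation}\label{glue}
T^{k_i}f_i=T^{k_j}f_j\ \hbox{ on }P_j,\qquad\hbox{whenever }P_j\subset P_i .
\end{equation}
Conversely, suppose (\ref{glue}) holds. The pieces form a finite closed cover, and their intersections are unions of pieces. So the maps $T^{k_i}f_i$ glue to a continuous map commuting with $T$. Their inverses glue in the same way, and we obtain a conjugacy.

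It remains to decide whether (\ref{glue}) has a solution. For $P_j\subset P_i$ we first test whether $f_i(P_j)=P'_j$. If so, $g=f_j^{-1}f_i$ is an automorphism of $P_j$, and (\ref{glue}) reads $g=T^{k_j-k_i}$.

If $P_j$ is finite, this condition is impossible or is a computable congruence on $k_j-k_i$. If $P_j$ is infinite, Proposition \ref{list} shows that $g^m=T^k$ for some $m\geq1$ and $k\in\ZZ$, which we find by search. The only power of $T$ that can equal $g$ is then $T^{k/m}$, provided $m$ divides $k$. We test this equality on $L(P_j)$.

Thus (\ref{glue}) is either impossible or equivalent to a computable finite system of linear equations and congruences in $k_1,\dots,k_d$. Such a system can be solved effectively, and a solution gives a conjugacy.
\end{proof}

\end{document}
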